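\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Expansive holomorphic maps]{Shadowing by periodic points and
hyperbolicity of expansive holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact chain recurrent set of a holomorphic map, in
any dimension, is hyperbolic if and only if the map is expansive near
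it. We deduce that hyperbolicity is a topological invariant in
holomorphic dynamics. For polynomial automorphisms of $\C^2$ this
settles the conservative case, left open by Bedford and Dujardin. We
also prove that expansion on the Julia set persists along stable
families of endomorphisms of $\PP^k$.
\end{abstract}

\section{Introduction}

Uniform hyperbolicity is a condition on the derivative of a map. Its
two most useful consequences, expansiveness and shadowing, are
topological, and one may ask whether they characterize it.

For smooth maps they do not. There are real analytic diffeomorphisms of
the torus which are conjugate to Anosov maps and have a non-hyperbolic
fixed point \cite{Le}, and for smooth maps even a H\"older conjugacy is
not enough \cite{Go}. Positive results need an extra hypothesis.
Ma\~n\'e \cite{Ma} asks that expansiveness persist under all $C^1$
perturbations. Castro, Oliveira and Pinheiro \cite{COP} ask for a
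continuous splitting and for uniform estimates along periodic orbits.
Their idea is our starting point: a conjugacy with a hyperbolic map
provides shadowing by periodic points, and shadowing carries the
estimates from the periodic orbits to the rest of the set.

For holomorphic maps one expects that no extra hypothesis is needed.
For repellers, such as Julia sets of hyperbolic rational maps, this
follows from the Schwarz lemma. Sets of saddle type are harder. Bedford
and Dujardin \cite{BD} proved that a \emph{dissipative} polynomial
automorphism of $\C^2$ is hyperbolic if it is topologically conjugate to
a hyperbolic one near the Julia set. Their method is two-dimensional,
and dissipation guarantees that a periodic point has at most one
eigenvalue of modulus one. For a merely continuous conjugacy, they left
the conservative case open. We know of no earlier result for sets of
saddle type in higher dimension.

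Here we solve the problem in every dimension, and we show that
expansiveness is the only topological information that is needed.

Let $X$ be a complex manifold of dimension $d$ with a Hermitian metric,
and let $f$ be a holomorphic map from an open subset of $X$ to $X$. It
may have critical points. A \emph{$\delta$-pseudo-orbit} is a sequence
$(y_k)_{k\in\Z}$ with $\dist(f(y_{k-1}),y_k)\le\delta$ for all $k$, and
an \emph{orbit} is a $0$-pseudo-orbit. Thus orbits are always
two-sided. Spaces of sequences carry the product topology and the shift
$\sigma$. A compact set $\La$ is \emph{invariant} if $f(\La)=\La$. It is
\emph{chain recurrent} if, moreover, for every $\delta>0$ each of its
points lies on a periodic $\delta$-pseudo-orbit contained in $\La$.

\begin{definition}[Hyperbolic set]
A compact invariant set $\La$ is \emph{hyperbolic} if there is a
splitting $T_{x_0}X=E^s(x)\oplus E^u(x)$, depending continuously on the
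orbit $x\subset\La$, such that $Df$ maps $E^s(x)$ into $E^s(\sigma x)$,
maps $E^u(x)$ isomorphically onto $E^u(\sigma x)$, and, for some
$C,\theta>0$ and all $n\ge0$,
$$
\|Df^n|_{E^s}\|\le Ce^{-\theta n},\qquad
\|(Df^n|_{E^u})^{-1}\|\le Ce^{-\theta n}.
$$
\end{definition}

\begin{definition}[Expansiveness near a set]
The map $f$ is \emph{expansive near $\La$} if there are a neighborhood
$V$ of $\La$ and $c>0$ such that any two orbits $x,z$ contained in $V$
with $\sup_k\dist(x_k,z_k)\le c$ are equal.
\end{definition}

\begin{maintheorem}\label{A}
Let $\La$ be a compact chain recurrent set of a holomorphic map $f$.
Then $\La$ is hyperbolic if and only if $f$ is expansive near $\La$.
\end{maintheorem}

\begin{remark}
Neither hypothesis can be dropped. The map $z^2+1/4$ is expansive
\emph{on} its Julia set, which is not hyperbolic. If $\La$ consists of
two saddles in $\C^2$ and one orbit of quadratic heteroclinic tangency
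between them, then $f$ is expansive near $\La$, but $\La$ is not
hyperbolic.
\end{remark}

We say that $(f,\La)$ and $(g,\La')$ are \emph{locally conjugate} if
there is a homeomorphism $\varphi$ between neighborhoods of $\La$ and
$\La'$ with $\varphi(\La)=\La'$ and $\varphi\circ f=g\circ\varphi$ near
$\La$.

\begin{maintheorem}\label{B}
Let $f$ be holomorphic, and suppose that $(f,\La)$ is locally conjugate
to $(g,\La')$, where $\La'$ is a hyperbolic set of a $C^1$ map $g$.
Assume that $\La$ is chain recurrent, or that $f$ and $g$ are
diffeomorphisms near these sets. Then $\La$ is hyperbolic.
\end{maintheorem}

For a polynomial automorphism of $\C^2$ of dynamical degree at least
two, let $J$ be the Julia set and $J^*\subset J$ the closure of the set
of saddle periodic points. The automorphism is called \emph{hyperbolic}
if $J$ is a hyperbolic set \cite{BS}. The next result has no hypothesis
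on the Jacobian.

\begin{maintheorem}\label{C}
A polynomial automorphism of $\C^2$ of dynamical degree at least two is
hyperbolic if and only if it is expansive near $J^*$. In particular, if
two such automorphisms are topologically conjugate on neighborhoods of
their sets $J^*$, and one is hyperbolic, then so is the other.
\end{maintheorem}

\begin{maincorollary}\label{D}
An expansive automorphism of a compact complex manifold satisfies Axiom
A and has no cycles. If it is transitive, or preserves a volume, then it
is Anosov.
\end{maincorollary}

We do not know whether the Anosov property holds without any recurrence
assumption.

The first step in the proofs is the case of a fixed point.

\begin{maintheorem}\label{E}
Let $f:(\C^d,0)\to(\C^d,0)$ be a holomorphic germ such that $Df(0)$ has
an eigenvalue of modulus one. Then every neighborhood of $0$ contains an
orbit other than the fixed point.
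\end{maintheorem}

For $d=1$ this follows from the work of P\'erez-Marco \cite{PM}. For
invertible germs with exactly one neutral eigenvalue, see
\cite{FLRT,LRT}; see also the small orbits theorem of Lyubich
\cite{Ly}. The hedgehogs of \cite{PM,FLRT,LRT} are invariant continua,
which is more than we claim. On the other hand, Theorem \ref{E} allows
any number of neutral eigenvalues, with any resonances.

The proof of Theorem \ref{A} follows the scheme of \cite{COP}, except
that shadowing and the periodic estimates are now conclusions. We write
the periodic pseudo-orbits near a given one as the domain of a
holomorphic map whose zeros are the true orbits. Expansiveness makes
this map proper, so it has a zero, and this is shadowing. By Theorem
\ref{E} its degree is one. The Schwarz lemma then bounds the derivative
of its inverse, independently of the period. When periodic points are
already known to be dense, the argument needs less than expansiveness on
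a neighborhood.

\begin{definition}[Isolated orbits]
A compact invariant set $\La$ \emph{has isolated orbits} if there is
$c>0$ such that, whenever $x$ is an orbit in $\La$ and $z$ is any orbit
with $\sup_k\dist(x_k,z_k)\le c$, we have $z=x$.
\end{definition}

\begin{maintheorem}\label{F}
Let $\La$ be a compact invariant set of a holomorphic map. If $\La$ has
isolated orbits and periodic points are dense in $\La$, then $\La$ is
hyperbolic.
\end{maintheorem}

Finally, the idea of \cite{COP} also answers a question about parameter
spaces. Let $(f_\la)$ be a holomorphic family of endomorphisms of
$\PP^k$ of degree at least two, parametrized by a connected complex
manifold. Let $J_\la$ be the support of the equilibrium measure of
$f_\la$. We call the family \emph{stable} if its repelling cycles in
$J_\la$ move holomorphically, in the sense of Berteloot, Bianchi and
Dupont \cite{BBD} (see Definition \ref{stable}).

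\begin{maintheorem}\label{G}
If one map in a stable family of endomorphisms of $\PP^k$ is uniformly
expanding on its Julia set, then all of them are.
\end{maintheorem}

This is classical for $k=1$. Astorg and Bianchi \cite{AB} proved it for
polynomial skew products, and Berger and Dujardin \cite{BeD} proved the
analogue for polynomial automorphisms of $\C^2$. To our knowledge the
general case was open.

\section{The local case: isolated fixed points}

In this section we prove Theorem \ref{E}. We write $|\cdot|$ for the
Euclidean norm of $\C^d$ and $\|\zeta\|=\sup_k|\zeta_k|$ for sequences.
The open ball of radius $r$ in the space of $n$-periodic sequences is
$$
D_n(r)=\{\zeta\in(\C^d)^{\Z/n\Z}:\ \|\zeta\|<r\}.
$$

The \emph{multiplicity} of an isolated zero $a$ of a holomorphic map
$\Phi:(\C^N,a)\to\C^N$ is the dimension of the local algebra
$\mathcal O_a/(\Phi)$. We use the following standard facts; see
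\cite[Chapter 5]{GH}.

\begin{lemma}\label{degree}
The multiplicity equals the local topological degree. It is positive,
and it is $1$ if and only if $D\Phi(a)$ is invertible.

Let $\Phi,\Psi$ be holomorphic maps to $(\C^d)^{\Z/n\Z}$, defined near
the closure of $D=D_n(r)$, with $\|\Phi\|>\eps$ and
$\|\Psi-\Phi\|\le\eps$ on $\partial D$. Then $\Phi$ and $\Psi$ have
finitely many zeros in $D$, and the sums $\deg\Phi$, $\deg\Psi$ of their
multiplicities are equal.
\end{lemma}

Finiteness holds because the zero sets are compact analytic subsets of
$D$, and the last assertion is Rouch\'e's theorem.

For a holomorphic map $g$ defined on an open subset of $\C^d$, put
$$
\Phi^g_n(\zeta)=\big(\zeta_k-g(\zeta_{k-1})\big)_{k\in\Z/n\Z}.
$$
If $g(p)=p$ and $(p,\dots,p)$ is an isolated zero of $\Phi_n^g$, let
$m_n(g,p)$ be its multiplicity. Item (3) below is a form of a lemma of
Shub and Sullivan \cite{SS}.

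\begin{lemma}\label{diagonal}
In this situation:
\begin{enumerate}
\item $m_n(g,p)=1$ if and only if no eigenvalue of $Dg(p)$ is an $n$-th
root of unity;
\item $m_n(g,p)\ge m_1(g,p)$;
\item if no eigenvalue of $Dg(p)$ is an $n$-th root of unity different
from $1$, then $m_n(g,p)=m_1(g,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative of $\Phi_n^g$ at $(p,\dots,p)$ is $I-S\otimes Dg(p)$,
where $S$ is the cyclic shift. Its eigenvalues are $1-\omega a$, where
$\omega^n=1$ and $a$ is an eigenvalue of $Dg(p)$. This gives (1).

The map $\Phi^g_n$ sends the diagonal $\Delta$ to itself, and its
restriction to $\Delta$ is $\Phi_1^g$. So restriction to $\Delta$ maps
the local algebra of $\Phi_n^g$ onto that of $\Phi_1^g$. This gives (2).

Let $\Delta'=\{\zeta:\sum_k\zeta_k=0\}$, and let $\pi'$ be the
projection onto $\Delta'$ along $\Delta$. The derivative preserves
$\Delta'$, and its eigenvalues there are those with $\omega\ne1$. Under
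the hypothesis of (3), $\pi'\circ\Phi_n^g$ is therefore a submersion at
$(p,\dots,p)$. It vanishes on $\Delta$, which has the dimension of its
fibers. Hence its components generate the ideal of $\Delta$ at that
point, and the map of local algebras is an isomorphism.
\end{proof}

We now move a neutral eigenvalue to a root of unity and count periodic
points. Perturbations of this kind are a familiar tool for computing
multiplicities, see for instance \cite{Zh}. What matters here is that
their allowed size does not depend on the period.

\begin{proof}[Proof of Theorem \ref{E}]
Suppose that $f$ is defined near the closed ball of radius $r$, and that
this ball contains no orbit other than $0$. We claim that there is
$\eps>0$ such that
\begin{equation}\label{boundary}
\|\Phi_n^f\|>\eps\quad\text{on }\partial D_n(r),\quad\text{for every }n\ge1.
\end{equation}
Otherwise there are periodic sequences $\zeta^j$ with $\|\zeta^j\|=r$
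whose jumps tend to zero. After shifting them we have $|\zeta_0^j|=r$.
A limit of a subsequence is then a nonzero orbit in the closed ball,
which is impossible.

The only zero of $\Phi_n^f$ in $D_n(r)$ is $0$. Consider $g=\omega f$,
where $|\omega|=1$ and $|\omega-1|\sup_{|z|\le r}|f(z)|\le\eps$. By
\eqref{boundary} and Lemma \ref{degree},
\begin{equation}\label{count}
\deg\Phi_n^g=m_n(f,0)\quad\text{for every }n\ge1.
\end{equation}

Let $a$ be an eigenvalue of $Df(0)$ with $|a|=1$, and let $q$ be a large
prime. No eigenvalue of $Df(0)$ is a primitive $q$-th root of unity, so
$m_q(f,0)=m_1(f,0)$ by Lemma \ref{diagonal}(3). The allowed values of
$\omega$ form an arc which does not depend on $q$. For large $q$, more
than $d$ of them make $\omega a$ a $q$-th root of unity, while at most
$d$ of them make $1$ an eigenvalue of $\omega Df(0)$. So we can choose
$\omega$ such that $Dg(0)$ has an eigenvalue which is a $q$-th root of
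unity, and does not have the eigenvalue $1$.

By Lemma \ref{diagonal}(1), $m_q(g,0)>1=m_1(g,0)$. Summing over the
fixed points $p$ of $g$ in the ball, and using \eqref{count} and Lemma
\ref{diagonal}(2), we get
$$
m_q(f,0)=\deg\Phi_q^g\ \ge\ \sum_p m_q(g,p)\ >\ \sum_p m_1(g,p)
=\deg\Phi_1^g=m_1(f,0).
$$
This is a contradiction.
\end{proof}

\section{The general case: expansive invariant sets}

In the four lemmas of this section, $f$ is holomorphic and $\La$ is a
compact invariant set with isolated orbits, with constant $c$.

By compactness there is $C_0\ge1$ with the following property. For each
$p\in\La$ there is a holomorphic chart $\psi_p$, defined on the unit
ball of $\C^d$, which sends $0$ to $p$, is $C_0$-bi-Lipschitz, and
covers the ball of radius $1/C_0$ around $p$. Let $r$ and $\delta$ be
small, and let $y$ be a $\delta$-pseudo-orbit in $\La$. Then the maps
$f_k=\psi_{y_k}^{-1}\circ f\circ\psi_{y_{k-1}}$ are defined near the
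closed ball of radius $r$. For $\|\zeta\|\le r$ we put
$$
\Phi_y(\zeta)=\big(\zeta_k-f_k(\zeta_{k-1})\big)_{k\in\Z}.
$$
We have $\|\Phi_y(0)\|\le C_0\delta$, and $(\psi_{y_k}(\zeta_k))_k$ is a
$C_0\|\Phi_y(\zeta)\|$-pseudo-orbit. If $y$ has period $n$, not
necessarily minimal, then $\Phi_y$ restricts to a holomorphic map from a
neighborhood of $\overline{D_n(r)}$ to the space of $n$-periodic
sequences. We always take $C_0r\le c$.

\begin{lemma}\label{proper}
For every small $r>0$ there is $\eps>0$ such that, for every $n$ and
every $n$-periodic $\eps$-pseudo-orbit $y$ in $\La$, we have
$\|\Phi_y\|>\eps$ on $\partial D_n(r)$.
\end{lemma}

\begin{proof}
Otherwise there are pseudo-orbits $y^j$ in $\La$ with jumps tending to
zero, and sequences $\zeta^j$ with $\|\zeta^j\|=r$ and
$\|\Phi_{y^j}(\zeta^j)\|\to0$. After shifting, $|\zeta_0^j|=r$. Put
$z^j_k=\psi_{y^j_k}(\zeta_k^j)$. Along a subsequence, $y^j$ converges to
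an orbit $y$ in $\La$ and $z^j$ converges to an orbit $z$. They satisfy
$\dist(y_k,z_k)\le C_0r\le c$ for all $k$, and
$\dist(y_0,z_0)\ge r/C_0$. This contradicts the choice of $c$.
\end{proof}

The property of shadowing by periodic points, which is assumed in
\cite{COP}, now comes for free.

\begin{lemma}\label{shadow}
For every $\beta>0$ there is $\delta>0$ such that, for every
$n$-periodic $\delta$-pseudo-orbit $y$ in $\La$, there is an
$n$-periodic orbit $z$ with $\dist(y_k,z_k)\le\beta$ for all $k$.
\end{lemma}

\begin{proof}
Take a small $r\le\beta/C_0$, take $\eps$ from Lemma \ref{proper}, and
put $\delta=\eps/C_0$. The map $\Psi=\Phi_y-\Phi_y(0)$ is $\eps$-close
to $\Phi_y$ and vanishes at $0$. By Lemma \ref{degree},
$\deg\Phi_y=\deg\Psi\ge1$. So $\Phi_y$ has a zero $\zeta\in D_n(r)$, and
we take $z_k=\psi_{y_k}(\zeta_k)$.
\end{proof}

For an orbit $x$ and a sequence of vectors $\xi_k\in T_{x_k}X$, put
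$$
(L_x\xi)_k=\xi_k-Df(x_{k-1})\,\xi_{k-1}.
$$

\begin{lemma}\label{schwarz}
Every periodic orbit $x$ in $\La$ is hyperbolic. There is a constant
$K$, independent of $x$, such that $\|\xi\|\le K\|L_x\xi\|$ for every
sequence $\xi$ which tends to zero at $\pm\infty$.
\end{lemma}

\begin{proof}
Let $n$ be any period of $x$. An orbit of $f^n$ contained in a small
enough neighborhood of $x_0$ gives an orbit of $f$ which stays $c$-close
to $x$, so it is constant. By Theorem \ref{E}, $Df^n(x_0)$ has no
eigenvalue of modulus one.

Fix $r$ and $\eps$ as in Lemma \ref{proper}, independently of $x$ and
$n$. Since orbits are isolated, the only zero of $\Phi_x$ in $D_n(r)$ is
$0$. Its derivative there is $L_x$, read in the charts and restricted to
$n$-periodic sequences. This operator is injective, because $1$ is not
an eigenvalue of $Df^n(x_0)$. Hence $\deg\Phi_x=1$.

By Lemma \ref{degree}, for each $u\in D_n(\eps)$ the map $\Phi_x-u$ has
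exactly one zero $G(u)$ in $D_n(r)$, and $D\Phi_x$ is invertible at
$G(u)$. So
$$
G:D_n(\eps)\to D_n(r)
$$
is holomorphic, $G(0)=0$ and $DG(0)=D\Phi_x(0)^{-1}$. The Schwarz lemma,
applied on complex lines through the origin, gives
$\|DG(0)\|\le r/\eps$. Therefore $\|\xi\|\le K\|L_x\xi\|$ for all
$n$-periodic $\xi$, with $K=C_0^2r/\eps$.

The period $n$ can be taken arbitrarily large. By periodizing, the
inequality holds for finitely supported $\xi$. By truncating, it holds
for all $\xi$ tending to zero.
\end{proof}

The passage from a bound of this kind to hyperbolicity goes back to
Perron and to Mather \cite{Mat}; see \cite{OPT} for a periodic version.
We give the proof, since $Df$ need not be invertible.

\begin{lemma}\label{uniform}
Let $\mathcal P$ be the closure, in the space of orbits, of the set of
periodic orbits contained in $\La$. Then there is a continuous invariant
splitting $E^s\oplus E^u$ over $\mathcal P$ which satisfies the
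estimates of a hyperbolic set.
\end{lemma}

\begin{proof}
Let $C_1\ge1$ bound $\|Df\|$ on $\La$, and choose $\theta>0$ with
$KC_1(e^\theta-1)\le1/2$. Let $x$ be a periodic orbit in $\La$, and let
$P^s,P^u$ be the projections of its hyperbolic splitting. For
$v\in T_{x_0}X$ define
$$
\xi_k=Df^kP^sv\quad(k\ge0),\qquad
\xi_{-k}=-(Df^k|_{E^u})^{-1}P^uv\quad(k\ge1).
$$
This sequence tends to zero at $\pm\infty$. The sequence $L_x\xi$ equals
$v$ at $k=0$ and vanishes elsewhere. Fix $N$, and put
$w_k=e^{\theta\min(|k|,N)}$ and $\eta_k=w_k\xi_k$. Then
$$
(L_x\eta)_k=w_k(L_x\xi)_k+(w_k-w_{k-1})Df(x_{k-1})\xi_{k-1},
$$
and $|w_k-w_{k-1}|\le(e^\theta-1)w_{k-1}$. Lemma \ref{schwarz} gives
$\|\eta\|\le K|v|+\frac12\|\eta\|$. Letting $N\to\infty$, we obtain
\begin{equation}\label{green}
\|Df^kP^s\|\le2Ke^{-\theta k}\ \ (k\ge0),\qquad
\|(Df^k|_{E^u})^{-1}P^u\|\le2Ke^{-\theta k}\ \ (k\ge1).
\end{equation}
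In particular $\|P^s\|\le2K$. The constants do not depend on $x$.

Now let $x\in\mathcal P$ be a limit of periodic orbits $x^j$. Along a
subsequence, the stable projections of $x^j$ converge at every time
$k\in\Z$. The limits are projections of constant rank which commute with
$Df$. On the limit of $E^u$ we have $|Df^kv|\ge e^{\theta k}|v|/(2K)$,
so $Df$ is an isomorphism between consecutive unstable spaces. Thus we
obtain an invariant splitting along $x$ which satisfies \eqref{green} at
all times.

Such a splitting is unique: $E^s$ is the set of vectors with a bounded
forward orbit, and $E^u$ is the set of vectors which admit a bounded
backward orbit along $x$. The same limiting argument, applied to any
convergent sequence in $\mathcal P$, now shows that it is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{F}]
Let $x$ be an orbit in $\La$ and $N\ge1$. The orbit of a periodic point
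of $\La$ close to $x_{-N}$ is, after a shift, close to $x$ at the times
$-N,\dots,N$. So $x\in\mathcal P$, and Lemma \ref{uniform} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
It is classical that a $C^1$ map is expansive near any hyperbolic set;
see \cite{Ru}. Conversely, suppose that $f$ is expansive near $\La$,
with neighborhood $V$. Let $V'$ be a compact neighborhood of $\La$
inside the interior of $V$, and let $\La'\supset\La$ be the union of the
orbits contained in $V'$. Both $\La$ and $\La'$ are compact invariant
sets with isolated orbits.

Let $x$ be an orbit in $\La$ and $N\ge1$. For each $\delta>0$ there is a
periodic $\delta$-pseudo-orbit $y$ in $\La$ with $y_{-N}=x_{-N}$. As
$\delta\to0$, we have $y_k\to x_k$ for $|k|\le N$. By Lemma
\ref{shadow}, $y$ is shadowed, with an error which tends to zero, by a
periodic orbit. For small $\delta$ this orbit lies in $V'$, hence in
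$\La'$. So every orbit in $\La$ is a limit of periodic orbits in $\La'$,
and Lemma \ref{uniform} for $\La'$ shows that $\La$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The chain recurrent set $R$ of a homeomorphism of a compact space is
chain recurrent in our sense. By Theorem \ref{A} it is hyperbolic, and
by Lemma \ref{shadow} periodic points are dense in it. This is
equivalent to Axiom A and the absence of cycles. If the automorphism is
transitive or preserves a volume, then $R$ is the whole manifold.
\end{proof}

\section{The parameter case: stable families of endomorphisms}

In this section $(f_\la)$ is a holomorphic family of endomorphisms of
$\PP^k$ of algebraic degree $D\ge2$. The set $J_\la$ is completely
invariant, and the repelling periodic points which it contains are dense
in it \cite{BrD,DS}.

\begin{definition}[Stable family]\label{stable}
The family is \emph{stable} if every parameter lies in a coordinate ball
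$B$ with the following property. For each $n$ there are finitely many
holomorphic maps $\gamma:B\to\PP^k$ whose values at every $\la\in B$ are
exactly the repelling fixed points of $f_\la^n$ in $J_\la$.
\end{definition}

When $k=2$, or when the parameter space is open in the space of all
endomorphisms of degree $D$, stability is equivalent to the
pluriharmonicity of the sum of the Lyapunov exponents of the equilibrium
measure \cite{BBD}.

By connectedness, it is enough to prove Theorem \ref{G} on one such ball
$B$, assuming that $f_0=f_{\la_0}$ is expanding on $J=J_{\la_0}$ for
some $\la_0\in B$. We may take the balls so small that the family lifts,
near $\overline B$, to a holomorphic family of homogeneous polynomial
maps $F_\la$ of $\C^{k+1}$.

Expanding sets move holomorphically under perturbation \cite{Jo}. So
there are a ball $B_0\subset B$ around $\la_0$ and maps
$h_\la:J\to\PP^k$, holomorphic in $\la\in B_0$, with
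$h_{\la_0}=\mathrm{id}$ and $h_\la\circ f_0=f_\la\circ h_\la$. Shrinking
$B_0$, the maps $h_\la$ are uniformly H\"older and $f_\la$ is uniformly
expanding on $h_\la(J)$, with constants independent of $\la\in B_0$.

Each periodic point $p\in J$ has a continuation $\gamma_p:B\to\PP^k$
given by stability. By the implicit function theorem and analytic
continuation, $\gamma_p(\la)=h_\la(p)$ on $B_0$, and
$\gamma_{f_0(p)}(\la)=f_\la(\gamma_p(\la))$ on $B$. For each $\la\in B$,
the points $\gamma_p(\la)$ are exactly the repelling periodic points in
$J_\la$.

We use the two constants theorem in this form. For each $\la\in B$ there
is $\kappa=\kappa(\la)>0$ such that, for plurisubharmonic $u$ and $t>0$,
\begin{equation}\label{two}
u\le0\text{ on }B,\quad u\le-t\text{ on }B_0
\quad\Longrightarrow\quad u(\la)\le-\kappa t.
\end{equation}
It follows by restricting $u$ to a complex line through $\la$ and
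$\la_0$.

\begin{lemma}\label{motion}
Let $\la\in B$.
\begin{enumerate}
\item The map $p\mapsto\gamma_p(\la)$ extends to a H\"older surjection
$h_\la:J\to J_\la$ with $h_\la\circ f_0=f_\la\circ h_\la$.
\item The map $f_\la$ has no critical point in $J_\la$.
\item There is $\chi>0$ such that, whenever $p\in J$ and $f_0^n(p)=p$,
all eigenvalues of $Df_\la^n(\gamma_p(\la))$ have modulus at least
$e^{\chi n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in J$ have period $n$. Lift $\gamma_p$ to a holomorphic map
$\Gamma_p:B\to\C^{k+1}\setminus\{0\}$. Then
$F_\la^n(\Gamma_p(\la))=a(\la)\Gamma_p(\la)$ for a holomorphic function
$a$ without zeros. Multiplying $\Gamma_p$ by a holomorphic $(D^n-1)$-th
root of $1/a$, we may assume that $a=1$. Since $|F_\la(z)|$ is uniformly
comparable to $|z|^D$, the nonzero periodic points of the maps $F_\la$
lie in a fixed shell. So $C^{-1}\le|\Gamma_p|\le C$ on $B$, with $C$
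independent of $p$.

(1) The function $u=\log(|\Gamma_p\wedge\Gamma_{p'}|/C^2)$ is
plurisubharmonic and nonpositive on $B$. It differs from
$\log\dist(\gamma_p,\gamma_{p'})$ by a uniformly bounded amount. On
$B_0$ it is at most $\alpha\log\dist(p,p')+O(1)$, where $\alpha$ is the
H\"older exponent of the local motion. By \eqref{two},
$$
\dist(\gamma_p(\la),\gamma_{p'}(\la))\le C(\la)\dist(p,p')^{\alpha\kappa}.
$$
Periodic points are dense in $J$, so the map extends to $J$. Its image
is the closure of the set of points $\gamma_p(\la)$, which is $J_\la$.

(2) Repelling points are not critical, so the functions
$\log|\det DF_\la(\Gamma_p(\la))|$ are pluriharmonic on $B$. They are
uniformly bounded above on $B$, and uniformly bounded below at $\la_0$.
By Harnack's inequality they are bounded below at $\la$, uniformly in
$p$. The claim follows by density.

(3) Let $u_p(\la)$ be $1/n$ times the logarithm of the spectral radius
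of $Df_\la^n(\gamma_p(\la))^{-1}$. This function is plurisubharmonic. It
is negative on $B$ by stability, and at most $-t$ on $B_0$ for some
$t>0$ independent of $p$. By \eqref{two} we can take $\chi=\kappa t$.
\end{proof}

We are now in a situation like that of \cite{COP}, with a semiconjugacy
in place of a conjugacy, and with bounds on eigenvalues in place of
bounds on products of norms. The following result, whose proof also
rests on shadowing by periodic points, covers this case.

\begin{theorem}[{\cite[Theorem 1.3]{Ka}}]\label{kalinin}
Let $A$ be a H\"older $GL(m,\mathbb R)$-cocycle over a two-sided
subshift of finite type. Suppose that, at every point of period $n$, all
eigenvalues of $A^n$ have modulus at least $e^{\chi n}$. Then for every
$\chi'<\chi$ there is $C$ such that
$\|A^n(\omega)^{-1}\|\le Ce^{-\chi'n}$ for all $\omega$ and $n\ge0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{G}]
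The map $f_0|_J$ is open and expanding, so it has a Markov partition
\cite{PU}. This gives a two-sided subshift of finite type $\Sigma$ and a
H\"older surjection $\pi:\Sigma\to J$ with
$\pi\circ\sigma=f_0\circ\pi$. Fix $\la\in B$. Since $\Sigma$ is totally
disconnected, the pullback of $T\PP^k$ by $h_\la\circ\pi$ has a H\"older
trivialization. By Lemma \ref{motion},
$A(\omega)=Df_\la(h_\la(\pi\omega))$ is an invertible H\"older cocycle
which satisfies the hypothesis of Theorem \ref{kalinin} with $\chi>0$.
As $h_\la\circ\pi$ maps onto $J_\la$, the map $f_\la$ is uniformly
expanding on $J_\la$.
\end{proof}

\section{On a question of E. Bedford and R. Dujardin}

We return to the topological invariance of hyperbolicity, first in
general and then for polynomial automorphisms.

\begin{proof}[Proof of Theorem \ref{B}]
The map $g$ is expansive near $\La'$. The conjugacy $\varphi$ is a
homeomorphism between compact neighborhoods, so $f$ is expansive near
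$\La$. If $\La$ is chain recurrent, Theorem \ref{A} concludes.

Suppose now that $f$ and $g$ are diffeomorphisms. The chain recurrent
set $R$ of $f|_\La$ is hyperbolic by Theorem \ref{A}. For $x\in\La$, let
$B^+(x)$ and $B^-(x)$ be the spaces of vectors in $T_xX$ whose forward,
respectively backward, orbit under $Df$ is bounded.

The forward orbit of $x$ converges to $R$, so $Df$ has an exponential
dichotomy along it. By the Hadamard--Perron theorem, the set of points
whose forward orbit stays $\beta$-close to that of $x$ has the same germ
$W^+$ at $x$ for all small $\beta$. This germ is a complex submanifold
with tangent space $B^+(x)$. In the same way we obtain $W^-$, with
tangent space $B^-(x)$.

These germs are defined topologically. So $\varphi$ maps them to the
germs of the local stable and unstable manifolds of $\varphi(x)$, which
are transverse and have complementary dimensions. Hence $W^+$ and $W^-$
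have complementary dimensions and meet only at $x$. Their local
intersection number is given by the map
$$
H_*(W^+,W^+\setminus\{x\})\to H_*(X,X\setminus W^-)
$$
on germs at $x$. It is therefore preserved by $\varphi$ up to sign, and
equals $\pm1$. If $W^-$ is the zero set of a holomorphic submersion $h$,
this number is the multiplicity of the zero $x$ of $h|_{W^+}$. By Lemma
\ref{degree} the intersection is transverse, that is,
$$
T_xX=B^+(x)\oplus B^-(x)\quad\text{for every }x\in\La.
$$

In particular no nonzero vector has a bounded two-sided orbit. By Sacker
and Sell \cite{SaS}, this implies that $B^+$ and $B^-$ are closed
subsets of $T_\La X$ on which $Df$ and $Df^{-1}$, respectively, contract
at a uniform exponential rate. Two closed families of complementary
subspaces are continuous, so $\La$ is hyperbolic.
\end{proof}

For polynomial automorphisms we need one more result, to pass from $J^*$
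to $J$.

\begin{theorem}[\cite{Du}]\label{dujardin}
Let $f$ be a polynomial automorphism of $\C^2$ of dynamical degree at
least two. If $J^*$ is a hyperbolic set, then $J=J^*$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{C}]
If $f$ is hyperbolic, it is expansive near $J\supset J^*$. Conversely,
if $f$ is expansive near $J^*$, then $J^*$ has isolated orbits, and
periodic points are dense in it by definition. By Theorem \ref{F} it is
hyperbolic, and $J=J^*$ by Theorem \ref{dujardin}.

For the second assertion, let $f_0$ be hyperbolic. Let
$\varphi:N_0\to N_1$ be a homeomorphism between open neighborhoods of
$J_0^*$ and $J_1^*$ which conjugates $f_0$ and $f_1$. This means that,
for $x,x'\in N_0$, we have $f_0(x)=x'$ if and only if
$f_1(\varphi(x))=\varphi(x')$. We do not assume that $\varphi$ matches
the Julia sets.

Let $q$ be a saddle of $f_1$ and $p=\varphi^{-1}(q)$. Then $p$ is
periodic, and the return maps at $p$ and $q$ are locally conjugate. So
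some neighborhood of $p$ contains no other orbit of the return map, and
$p$ is hyperbolic by Theorem \ref{E}. It is neither a sink nor a source,
since these are topological properties. Hence $p$ is a saddle, and
$\varphi^{-1}(J_1^*)\subset J_0^*$. As $f_0$ is expansive near $J_0^*$,
the map $f_1$ is expansive near $J_1^*$. By the first assertion it is
hyperbolic.
\end{proof}

\end{document}
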